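\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\newcommand{\BA}{\mathbb A}\newcommand{\BC}{\mathbb C}\newcommand{\BF}{\mathbb F}
\newcommand{\BP}{\mathbb P}\newcommand{\BQ}{\mathbb Q}\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}\newcommand{\CE}{\mathcal E}\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}\newcommand{\CR}{\mathcal R}\newcommand{\CS}{\mathcal S}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\PGL}{\mathrm{PGL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sym}{\mathrm{Sym}}\newcommand{\As}{\mathrm{As}}\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\NE}{\mathrm N_E}\newcommand{\NK}{\mathrm N_K}\newcommand{\Eis}{\mathrm{Eis}}
\DeclareMathOperator{\val}{val}\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\diag}{diag}
\newcommand{\bs}{\backslash}\newcommand{\s}{\mathbf s}\newcommand{\wt}{\widetilde}
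\newcommand{\hs}[2]{\langle #1,#2\rangle}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newtheorem{thm}{Theorem}[section]\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Twisted Co-periods and Central Symmetric Cube $L$-values over $\BQ$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
There is no cubic metaplectic cover over $\BQ$, but the cubic theta series of $K=\BQ(\sqrt{-3})$ restrict to ordinary automorphic functions on every rational quaternion algebra $B$ containing $K$. Let $\pi$ be a cuspidal representation of $\PGL(2)$ over $\BQ$ without complex multiplication by $K$. We prove that the resulting co-period on $B$ is non-zero exactly when $L(1/2,\pi,\Sym^3)\neq0$ and the local root numbers of the symmetric cube are the Hasse invariants of $B$. Locally, we match toric integrals of the cubic theta representation with orbital integrals on a Weil representation. Globally, we factor the triple product period of a pure cubic base change into a co-period and a toric period, and we study it with an Eisenstein series on $G_2$. As an application, we obtain non-vanishing of central $L$-values twisted by infinitely many pure cubic fields.
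\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Central values of automorphic $L$-functions are often detected by period integrals. The model cases on $\GL_2$ are the toric period of Waldspurger \cite{Wal85} and the trilinear period of Harris--Kudla \cite{HK04}. In both, the local root numbers single out a quaternion algebra, and the period on that algebra is non-zero exactly when the central value is.

For the symmetric cube, the analytic theory is due to Shahidi \cite{Sha89}, Bump--Ginzburg--Hoffstein \cite{BGH96} and Kim--Shahidi \cite{KS99}. The relevant period involves a covering group. Over a field containing $\mu_3$, Ginzburg--Jiang--Rallis \cite{GJR01} integrated a cusp form against two cubic theta series, and showed that if this \emph{co-period} is non-zero then so is the central value. Hoffstein--Jung--Lee \cite{HJL23} used this to produce non-vanishing values. Cai--Fan--She \cite{CFS25} computed the local multiplicities away from $3$, conjectured the converse together with an Ichino--Ikeda type formula, and predicted an epsilon dichotomy.

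These results on periods require $\mu_3$ to lie in the base field, so they do not apply to classical modular forms or to elliptic curves over $\BQ$. In this paper we prove both directions of the criterion over $\BQ$, with the dichotomy, for a Galois twist of the co-period.

Let $K=\BQ(\sqrt{-3})$, with quadratic character $\eta$, and let $G=\PGL_2$. Write $\BA$ for the adeles of $\BQ$ and $[H]=H(\BQ)\bs H(\BA)$. Let $\Theta$ be the space of theta series on the cubic cover of $G(\BA_K)$ \cite{Pat77,KP84}. A quaternion algebra over $\BQ$ containing $K$ has the form
\[B=B_b=\left\{\mat{z_1}{bz_2}{\bar z_2}{\bar z_1}: z_1,z_2\in K\right\},\qquad b\in\BQ^\times.\]
Put $G_b=B^\times/\BQ^\times$. The cover splits canonically over $G_b(\BA)$, so each $\theta\in\Theta$ restricts to a function on $[G_b]$.

\emph{Throughout, $\pi$ is a cuspidal automorphic representation of $G(\BA)$ with $\pi\not\cong\pi\otimes\eta$.} Let $\pi^B$ be its Jacquet--Langlands transfer to $G_b$, or zero if there is none. The \emph{twisted co-period} is
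\[\CP_B(\varphi,\theta)=\int_{[G_b]}\varphi(g)\theta(g)\,dg,\qquad\varphi\in\pi^B,\ \theta\in\Theta.\]
At a prime split in $K$, the local component of $\Theta$ is the tensor product $\sigma_+\otimes\sigma_-$ studied in \cite{CFS25}. Let $\varepsilon(B_v)=\pm1$ be the Hasse invariant, and put $\varepsilon(\pi_v,\Sym^3)=\varepsilon(1/2,\pi_v,\Sym^3)$. Our main result is the following.

\begin{thm}[Subsection \ref{proofs}]\label{main}
Let $B$ be a quaternion algebra over $\BQ$ containing $K$. Then $\CP_B\neq0$ if and only if
\[L(1/2,\pi,\Sym^3)\neq0\quad\text{and}\quad\varepsilon(\pi_v,\Sym^3)=\varepsilon(B_v)\ \text{ for all }v.\]
\end{thm}

\begin{remark}\label{rem}
An algebra $B$ contains $K$ exactly when it is split at all primes $p\equiv1\pmod3$. At such a prime, $\varepsilon(\pi_p,\Sym^3)=-1$ only for the Steinberg representation \cite[Appendix A]{CFS25}. So the theorem decides whether $L(1/2,\pi,\Sym^3)$ vanishes whenever $\pi$ is not Steinberg at one of these primes. For Maass forms on $\SL_2(\BZ)$ the algebra is $M_2(\BQ)$, and the theta series are restricted from hyperbolic $3$-space to modular curves. For holomorphic forms it is definite.
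\end{remark}

Our second result explains the first. For $a\in\BQ^\times$ let $E=E_a=\BQ[\xi]/(\xi^3-a)$. This is a pure cubic field, or $\BQ\times K$ if $a$ is a cube. Its permutation representation is $1\oplus\rho_a$. Here $\rho_a$ is induced from the Kummer character $\chi_a$, which we view on the norm one torus $K^1\cong K^\times/\BQ^\times\subset G_b$. Let $\pi_E$ be the base change of $\pi$ \cite{JPSS81}. It is cuspidal, and the parameter of its twisted triple product $L$-function is
\begin{equation}\label{asai}
\As(\pi_E)=\Sym^3\pi\oplus(\pi\otimes\rho_a).
\end{equation}
Call $\pi_E$ \emph{distinguished} if $\int_{[G]}$ is non-zero on it. Put $\ell_a(\varphi)=\int_{[K^1]}\varphi(u)\chi_a(u)\,du$. The next theorem realizes \eqref{asai} on periods. It follows from an exact identity, Theorem \ref{identity}.

\begin{thm}[Subsection \ref{triple}]\label{factor}
The representation $\pi_{E_a}$ is distinguished if and only if there is a $B\supset K$ such that both $\CP_B$ and $\ell_a$ are non-zero on $\pi^B$.
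\end{thm}

Our last result is an application in which no covering group appears.

\begin{thm}[Subsection \ref{proofs}]\label{cubic}
Suppose that $L(1/2,\pi,\Sym^3)\neq0$ and that $\pi_p$ is not the Steinberg representation for any $p\equiv1\pmod 3$. Then $L(1/2,\pi\otimes\rho_a)\neq0$ for infinitely many pure cubic fields $E_a$.

In particular, let $C/\BQ$ be an elliptic curve without complex multiplication, with $L(2,\Sym^3C)\neq0$ and with no prime $p\equiv1\pmod3$ of split multiplicative reduction. Then $C(\BQ(\sqrt[3]a))$ and $C(\BQ)$ have the same rank for infinitely many pure cubic fields.
\end{thm}

\begin{remark}
We do not prove an Ichino--Ikeda formula for $|\CP_B|^2$. We work only over $\BQ$, so the conjecture of \cite{CFS25} over fields containing $\mu_3$ is not treated. Neither are algebras $B$ that do not contain $K$.
\end{remark}

We close the introduction with an outline of the proof.
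\begin{itemize}
\item We expand the toric period $\ell_a(\theta)$ as a sum of orbital integrals over $\BQ^\times$. We do the same for the $[G]$-period of the theta series on $G(\BA_E)$ that Mao--Rallis \cite{MR00} used for cubic base change. The two expansions agree term by term. For the unit element this is the relation between cubic exponential sums and Gauss sums (compare \cite{Pat03}). For the Hecke operator at an inert prime it is a non-split form of the Duke--Iwaniec identity \cite{DI93}. Averaging over primes isolates $\pi$ and gives Theorem \ref{factor}.
\item If $\CP_B\neq0$, we unfold a metaplectic Eisenstein series and find that $\ell_a\neq0$ for infinitely many $a$. Known results on triple products then give one half of Theorem \ref{main}.
\item For the other half, the obstacle is that $L(1/2,\pi\otimes\rho_a)$ might vanish for every $a$ (compare \cite[Remark 1.7]{CFS25}). We remove it with the residual representation of $G_2$ that exists when $L(1/2,\pi,\Sym^3)\neq0$. We show that it has a non-zero Fourier coefficient attached to some $E_a$, and that this forces $\pi_{E_a}$ to be distinguished. This step was suggested by Gross's conjecture on such coefficients (see \cite{BHLS25}).
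\end{itemize}

\section{Local orbital integrals}
In this section we define two kinds of orbital integrals and compare them for unramified data.

Let $\psi$ be the standard character of $\BQ\bs\BA$. On $K$ and $E$ we compose it with the trace. Put $n(z)=\mat1z01$, $d(t)=\mat t001$, $w=\mat0110$ and $N=\{n(z)\}$. Additive measures are self-dual. On $p$-adic tori the maximal compact subgroup has volume one. On $G$ we use $dg=|t|^{-1}dz\,d^\times t\,dk$ for $g=n(z)d(t)k$. The words \emph{split} and \emph{inert} refer to $K$. We write $\CS(\BQ_v^\times)$ for the Schwartz functions on $\BQ_v$ that vanish to infinite order at $0$.

\subsection{Metaplectic group}
Put $K_v=K\otimes\BQ_v$. Take the Kazhdan--Patterson cubic cover of $\GL_2(K_v)$ with parameter $c=2$ (see \cite[\S2.1]{CFS25}). The scalars lift to a central subgroup, and we let $\wt G(K_v)$ be the quotient. The preferred lift $\s(t)$ of $d(t)$ satisfies
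\[\s(t)\s(t')=\hs t{t'}\s(tt'),\qquad w\s(t)w^{-1}=\s(t^{-1}).\]
Here $\hs\cdot\cdot$ is the inverse of the cubic Hilbert symbol, multiplied over the places above $v$. Galois conjugation lifts to an automorphism $\sigma$ of the cover that inverts $\mu_3$. In particular,
\begin{equation}\label{galois}
\hs{\bar t}{\bar t'}=\hs t{t'}^{-1}.
\end{equation}

Let $j_b=d(b)w\in G_b$. The involution $\mathrm{Ad}(j_b)\circ\sigma$ fixes $G_b(\BQ_v)$ pointwise and inverts $\mu_3$. So every $g\in G_b(\BQ_v)$ has a unique fixed lift $\iota_b(g)$, and $\iota_b$ is a splitting. It is the only one, since $G_b(\BQ_v)$ has no character of order $3$. It agrees with the Kubota splitting on the maximal compact subgroup when $v\nmid6b\infty$, and globally with the splitting of $G(K)$. Solving for the fixed lifts gives
\begin{equation}\label{iota}
\iota_b(j_b)=\s(b)w,\qquad\iota_b(u)=\hs bu\s(u)\quad(u\in K^1_v),
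\end{equation}
where we identify $u$ with $d(u)$. The Kummer character is $\chi_a(u)=\hs ua$. By Kummer theory, the $\chi_a$ with $a\in\BQ^\times/\BQ^{\times3}$ are all the characters of $[K^1]$ of order dividing $3$.

\subsection{Preliminaries on exceptional representations}
Let $\Theta_v$ be the exceptional representation attached to the character $\s(t^3)\mapsto|t|_K^{1/2}$. We use the following facts from \cite{KP84}; see also \cite[\S2.2]{CFS25}.

The representation $\Theta_v$ has a unique Whittaker model, with which we identify it. The functions $t\mapsto W(\s(t))$ include $\CS(K_v^\times)$. For each $W$ and $\nu\in K_v^\times$,
\begin{equation}\label{gauge}
r\mapsto|r|_K^{-1}W(\s(\nu r^3))\quad\text{extends to a Schwartz function on }K_v.
\end{equation}
At finite places this holds because $\s(r^3)$ acts on the Jacquet module by $|r|_K$. At infinity it holds because $W(\s(t))=|t|_K^{1/3}\varphi_1(t)+|t|_K^{2/3}\varphi_2(t)$ with $\varphi_1,\varphi_2$ Schwartz.

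At a place of $K$ above $p\nmid6$, the spherical function $W^0(\s(t))$ is supported on integral $t$. For such $t$ it satisfies $W^0(\s(p^3t))=|p|_KW^0(\s(t))$, and
\begin{equation}\label{spherical}
W^0(\s(t))=1,\quad\int_{\CO^\times}\hs rt\psi(r/t)\,dr,\quad0\qquad\text{for }\val t=0,1,2.
\end{equation}
This is \cite[Theorem I.4.2]{KP84}. In our normalization it can be read off from the Jacquet integral, since $wn(z)$ has torus component $\s(z^{-2})$ for $|z|>1$.

\subsection{Preliminaries on Weil representations}
The group $\SL_2(E_v)$ acts symplectically on the $8$-dimensional twisted tensor cube of its standard representation, and the metaplectic double cover splits over it \cite{Kaz90,MR00}. Let $\omega_m$ be the Weil representation for $\psi(m\,\cdot)$, realized on $\CS(\BQ_v\oplus E_v)$. Then
\begin{align}
\omega_m(n(z))\phi(x,y)&=\psi\Big(m\,\frac{\NE(y+xz)-\NE y}{x}\Big)\phi(x,y+xz),\label{weiln}\\
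\omega_m(\diag(e,e^{-1}))\phi(x,y)&=\eta(\NE e)\,|\NE e|\,\phi(x\NE e,\,ye^{-2}\NE e).\label{weilt}
\end{align}
To identify the character in \eqref{weilt}, note that the local characters form an idele class character of $E$. At a place of $E$ of degree one, $\SL_2$ acts through a quaternary quadratic space of discriminant $-3$, so the character there is $\eta$.

Let $\Omega_v$ be the space of functions $\Phi(m;x,y)$ on $\BQ_v^\times\times\BQ_v\times E_v$ that are Schwartz in $(x,y)$ and satisfy
\begin{equation}\label{homog}
\Phi(mc^{-2};cx,cy)=\eta(c)|c|^{-1}\Phi(m;x,y),\qquad c\in\BQ_v^\times.
\end{equation}
Let $\SL_2(E_v)$ act on $\Phi(m;\cdot)$ by $\omega_m$, and put $d(e)\Phi(m;x,y)=\Phi(m\NE e;x,y/e)$. This defines an action of $\GL_2(E_v)$. By \eqref{weilt} and \eqref{homog} it factors through $G(E_v)$.

Write $y=y_0+y_1\xi+y_2\xi^{-1}$, so that $\NE y=y_0^3+ay_1^3+a^{-1}y_2^3-3y_0y_1y_2$. On $\SL_2(\BQ_v)$ we have $\omega_m=\omega'_m\otimes\omega''_m$. The first factor, in the variables $(x,y_0)$, is the Weil representation for $\Sym^3$. The second is that of the quadratic form $-3my_1y_2$. So the action of $G(\BQ_v)$ does not depend on $a$ in these coordinates, and
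\begin{equation}\label{eta}
\omega'_m(n(z)\diag(t,t^{-1}))\phi(0)=\eta(t)|t|^2\phi(0).
\end{equation}
Put $\widehat\Phi(m;x,y_0,y_1,u)=\int\Phi(m;x,y_0,y_1,y_2)\psi(3uy_2)\,dy_2$. In this model $\omega''_m$ is the linear action on the vector $(my_1,u)$. The group $G$ acts transitively on the triples $(m,y_1,u)$ with $(y_1,u)\neq0$, taken up to the scaling in \eqref{homog}. The stabilizer of $(1,0,1)$ is $N$.

Let $p\nmid6a$. The spherical vector $\Phi^0$ is the characteristic function of $\BZ_p\oplus\CO_{E_p}$ for $m$ a unit, and is zero for $\val m$ odd. Suppose that $a$ is a cube in $\BQ_p$, which is automatic for $p$ inert. Then $E_p=\BQ_p\times K_p$, and we write $y=(Y,Z)$. Let
\[T_p=p^{-1/2}\Big(\sum_{z\bmod p}n(z)d(p)+d(p^{-1})\Big)\]
be the Hecke operator of the first factor of $G(E_p)$. Then $T_p\Phi^0$ is supported on $\val m$ odd. For $\val m=-1$ it is supported on integral $(x,y)$, and \eqref{weiln} and \eqref{homog} give
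\begin{equation}\label{hecke}
p^{1/2}\,T_p\Phi^0(m;x,y)=\begin{cases}\psi(-m\NE y/x),&p\nmid x,\\
p\,1_{p\mid Y,\ p\mid\NK Z}+\eta(p)\,p\,1_{p\mid Z},&p\mid x.\end{cases}
\end{equation}
If $p$ is split, this is symmetric in the three coordinates of $E_p=\BQ_p^3$. If $p$ is inert, the second line vanishes on $y_1=0$ and on $y_2=0$. We also write $T_p$ for the Hecke operator of $G_b(\BQ_p)$ when $p\nmid 6b$.

\subsection{Orbital integrals}
For $x\in\BQ_v^\times$, $\Phi\in\Omega_v$, $W\in\Theta_v$ and $b\in\BQ_v^\times$, define
\begin{align*}
O_\Phi(x)&=\int_{N\bs G}\int_{\BQ_v}\widehat{g\Phi}(1;x,y_0,0,1)\,\psi(y_0^3/x)\,dy_0\,dg,\\
O_{b,W}(x)&=\int_{b\NK\nu=x}W(\s(\nu))\,\hs{b/\NK\nu}{\nu}\,d\nu.
\end{align*}
The second integral is over a coset of $K_v^1$, and is zero if $x/b$ is not a norm. By \eqref{galois} we have $\hs{\NK\nu}e=\hs\nu{e/\bar e}$. Together with \eqref{iota}, this gives
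\begin{align}
O_{b/a,W}(b\NK\nu/a)&=\hs{b/(a\NK\nu)}{\nu}\int_{K_v^1}W(\s(\nu)\iota_b(u))\chi_a(u)\,du,\label{toric}\\
O_{b\NK e,\,\s(e)W}&=\hs{\NK e/b}{e}\,O_{b,W}\qquad(e\in K_v^\times).\label{change}
\end{align}

A \emph{datum} $D$ is either a vector $\Phi$ (first kind) or a formal sum of pairs $(b,W)$ (second kind). We define duals and dilations as follows.
\begin{itemize}
\item $\Phi^\vee$ is obtained by exchanging $y_1$ and $y_2$, and $R_t\Phi=\eta(t)\Phi(m;x,y_0,y_1/t,ty_2)$.
\item $(b,W)^\vee=(b,\iota_b(j_b)W)$ and $R_t(b,W)=(bt^3,W)$.
\end{itemize}
In both cases a change of variables gives
\begin{equation}\label{dilate}
O_{R_tD}(x)=O_D(x/t^3),\qquad O_{(R_tD)^\vee}(x)=O_{D^\vee}(t^3x).
\end{equation}
Since $O_{b,W}$ is unchanged when $W$ is translated by $\iota_b(K_v^1)$, formula \eqref{change} holds with the same constant for the duals. We may therefore move $b$ within its norm class without changing $O_D$ or $O_{D^\vee}$. In particular, for $t=\NK r$ we can realize $R_t$ as the operator $\s(r^{-3})$ on $W$.

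\begin{lem}\label{decomp}
The following holds for data of either kind.
\begin{enumerate}
\item Every element of $\CS(\BQ_v^\times)$ has the form $O_D$.
\item Every $D$ can be written as $D_1+D_2$ with $O_{D_1},O_{D_2^\vee}\in\CS(\BQ_v^\times)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) For the second kind, use that the Kirillov model contains $\CS(K_v^\times)$. For the first, we may prescribe $g\mapsto\widehat{g\Phi}(1;\cdot,\cdot,0,1)$ freely, with compact support, on a slice transversal to $N$. To obtain $f\in\CS(\BQ_v^\times)$, take a bump function in $g$ times $f(x)\varphi(y_0)\psi(-y_0^3/x)$, where $\int\varphi=1$.

(2) We first describe $O_D$ near $0$. Use the Iwasawa decomposition and split the torus into square classes. Then $O_\Phi(x)$ is a finite sum of terms
\[\int\eta(c)|c|^{-1}\int\phi(c^3x,y,1/c)\,\psi\big(y^3/(c^3x)\big)\,dy\,d^\times c\]
with $\phi$ Schwartz. Fix $x_0$. By non-stationary phase, $\varphi(r,u)=\int\phi(x_0r^3,ry,u)\psi(y^3/x_0)\,dy$ extends to a Schwartz function on $\BQ_v^2$. So $O_\Phi(x_0t^3)$ is a finite sum of terms $|t|\int\eta(c)\varphi(ct,1/c)\,d^\times c$. Similarly, by \eqref{gauge}, $O_{b,W}(x_0t^3)$ is for $t\in\NK K_v^\times$ a finite sum of terms $|t|\int_{\NK r=t}\varphi(r)\,dr$ with $\varphi\in\CS(K_v)$. In both cases the Mellin transforms in $t$ are Tate integrals.

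If $v=p$, it follows that $O_{P(\tau)D}\in\CS(\BQ_p^\times)$, where $\tau=R_{p^{-2}}$ and $P(\tau)=(\tau-p^{-2})^2$. The Laurent polynomials $P(\tau)$ and $P(\tau^{-1})$ are coprime. B\'ezout's identity and \eqref{dilate} give the decomposition.

If $v=\infty$, then $\int_0^\infty O_D(\pm t^3)t^s\,d^\times t$ has at most double poles, at $s=-1,-2,\dots$, and decays rapidly in vertical strips. The function
\[h(s)=\Big(\frac{\sin\pi s}\pi\Big)^2\sum_{k\in\BZ,\ k\neq0}\mathrm{sgn}(k)\,e^{s^2-k^2}\,\frac{1-2k(s-k)}{(s-k)^2}\]
is entire, odd and rapidly decreasing in vertical strips, and $1+h$ vanishes doubly at the negative integers. Write $h(s)=\int_0^\infty\check h(t)t^s\,d^\times t$ and put $D_{1,2}=\frac12\big(D\pm\int\check h(t)R_tD\,d^\times t\big)$. By \eqref{dilate}, the Mellin transforms of $O_{D_1}$ and $O_{D_2^\vee}$ both acquire the factor $(1+h)/2$. So they are entire.
\end{proof}

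\subsection{Unramified calculation}
\begin{prop}\label{FL}
Let $p\nmid6ab$.
\begin{enumerate}
\item We have $O_{\Phi^0}=O_{b/a,W^0}$. This function $O^0$ is supported on integral norms, is bounded by $1$, and equals $1$ on $\BZ_p^\times$.
\item If $p$ is inert, then $O_{T_p\Phi^0}=O_{b/a,T_pW^0}$. This function $O^1$ is supported on $\val x=-2$. There, with $\chi$ a character of $\BF_{p^2}^\times$ of order $3$,
\[O^1(x)=p^{-1/2}\sum_{z\in\BF_{p^2},\ \NK z=ap^2x}\chi(z)\psi(\Tr\,z/p).\]
\end{enumerate}
\end{prop}
\begin{proof}
For spherical $\Phi$ we have
\begin{equation}\label{iwasawa}
O_\Phi(x)=\iiint\Phi(t^3;x,y_0/t,0,y_2/t)\,\psi(y_0^3/x+3y_2)\,dy_0\,dy_2\,|t|^{-1}d^\times t.
\end{equation}

(1) Put $J(x)=\int_{\BZ_p}\psi(y^3/x)\,dy$. Then $J(p^3x)=J(x)/p$ for integral $x$, and $J(x)=1/p$ if $\val x=2$. Let $x=p^{3k}x_0$ with $0\leq\val x_0\leq2$. By \eqref{homog} and \eqref{iwasawa},
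\[O_{\Phi^0}(x)=\sum_{0\leq i\leq k}\eta(p)^ip^{-i}J(x/p^{3i})=p^{-k}J(x_0)\sum_{0\leq i\leq k}\eta(p)^i.\]
This gives the stated properties. Put $b'=b/a$.

Suppose that $p$ is inert. Then $J(x_0)=0$ for $\val x_0=1$. The integrand of $O_{b',W^0}$ at $\nu=p^iu$, with $u$ a unit, is $W^0(\s(p^i))\hs pu^{-3i}=W^0(\s(p^i))$. By Stickelberger's theorem the cubic Gauss sum over $\BF_{p^2}$ equals $p$, so $W^0(\s(p))=1/p$. The two functions now agree by \eqref{spherical}.

Suppose that $p$ is split, and write $\nu=(\nu_1,\nu_2)$. Let $\{\cdot,\cdot\}$ and $W_1(t)=W^0(\s(t))$ be the symbol and the spherical function at the first place above $p$. Those at the second place are their complex conjugates. The integrand is
\[W_1(\nu_1)\overline{W_1(\nu_2)}\,\{b'/(\nu_1\nu_2),\nu_1/\nu_2\}.\]
Multiplying $\nu_1$ or $\nu_2$ by $p^3$ divides it by $p$. This accounts for the factor $(k+1)p^{-k}$, so we may take $k=0$. For valuations $(0,0)$ and $(1,1)$ the integrand is $1$ and $1/p$. For $(1,0)$ it is
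\[W_1(\nu_1)\{b'\nu_2,p\}=\int_{\BZ_p^\times}\{r,p\}\psi(r/x)\,dr,\]
and for $(0,1)$ it is the conjugate. These two add up to $J(x)$.

(2) Insert \eqref{hecke} in \eqref{iwasawa}. The shell $\val t=2j-1$ contributes only when $\val x=1-3j$. The phases in $y_0$ cancel, and the contribution is
\[(-1)^{j-1}p^{-1/2}\int_{p^{-j}\BZ_p}\psi\big(3y-y^3/(ax)\big)\,dy.\]
This vanishes for $j\geq2$ because of the linear term. It vanishes for $j\leq0$ because cubing permutes $\BF_p$. For $j=1$ and $ap^2x=r^3$, it equals $p^{-1/2}\sum_{y\in\BF_p}\psi((y^3-3ry)/p)$.

Every $y\in\BF_p$ equals $z+r/z$ for exactly two $z$ in the disjoint union of $\BF_p^\times$ and $\{\NK z=r\}$, and then $y^3-3ry=z^3+r^3/z^3$. So twice the last sum is
\[\sum_{z\in\BF_p^\times}\psi\Big(\frac{z+r^3/z}p\Big)+\sum_{\NK z=r^3}(1+\chi+\bar\chi)(z)\,\psi\Big(\frac{\Tr\,z}p\Big).\]
The split and non-split Kloosterman sums cancel, and the sums with $\chi$ and $\bar\chi$ are equal. Hence $O_{T_p\Phi^0}=O^1$.

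For the other side we may take $b=1$, by \eqref{change}. Put $\delta=\sqrt{-3}$. The matrix
\[\mat1\delta{-1}\delta=n(1)\mat200\delta\mat10{-1/\delta}1\]
conjugates $G(\BQ_p)$ onto $G_1(\BQ_p)$. So one of the $p+1$ translates in $T_pW^0$ is $n(1)\s(p)W^0$, and $K_p^1$ permutes the translates transitively. Since $\chi_a$ is trivial at $p$,
\[O_{1/a,T_pW^0}(x)=p^{-1/2}(p+1)\int_{\NK\nu=ax}\psi(\Tr\,\nu)\,W^0(\s(\nu)\s(p))\,\hs{\NK\nu}\nu^{-1}d\nu.\]
At $\nu=p^iu$ the integrand is $\psi(\Tr\,\nu)\hs puW^0(\s(p^{i+1}))$. The integral vanishes unless $i=-1$, and in that case we get $O^1(x)$.
\end{proof}

We also need the Kloosterman identity of \cite{MR00} in our normalization. For $\Phi\in\Omega_v$ and $h\in C_c^\infty(N\bs G,\psi)$, put
\[I_\Phi(\zeta)=\frac{\eta(x)}{|x|^2}\int_{E_v}\Phi(m;x,y)\,\psi\Big(\frac{m\NE y-\Tr\,y}x\Big)dy,\qquad I_h(\zeta)=\int h(d(-\zeta)wn(z))\psi(-z)\,dz.\]
Here $\zeta=1/(mx^2)$, and $I_\Phi$ is well defined by \eqref{homog}. Let $h^0$ be the spherical function supported on $NG(\BZ_p)$ with $h^0(1)=1$.

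\begin{lem}\label{Kl}
Let $p\nmid6a$. Then $I_{\Phi^0}=I_{h^0}$. If $p$ is inert, then $I_{T_p\Phi^0}=I_{T_ph^0}$.
\end{lem}
\begin{proof}
By equivariance under $N$, we may replace $T_p$ by $d(p)$ on both sides. Suppose first that $a$ is a cube. We treat both identities by translating by $d(p^i)$ with $i=0,1$. Both sides vanish unless $\zeta=p^i/(mx^2)$ with $m$ a unit and $x$ integral, and both equal $p^{-i}$ if $x$ is a unit. For $p\mid x$ and $u\in\BZ_p$, the integral $\int_{\CO_{K_p}}\psi((u\NK Z-\Tr\,Z)/x)\,dZ$ is $\eta(x)|x|\psi(-1/(ux))$ if $u$ is a unit, and zero otherwise. So both sides equal
\[p^{-i}|x|^{-1}\int_{\BZ_p^\times}\psi\Big(-\frac{p^iY+1/(mY)}x\Big)dY.\]

If $E_p$ is a field, then $p$ is split, and we compare with the algebra $\BQ_p^3$. Let $p\mid x$ and integrate against a character $\mu$ of $m\in\BZ_p^\times$. If $\mu=1$ and $\val x=1$, the result depends only on the sum of $\psi(\Tr\,y/p)$ over the non-units modulo $p$. This sum is $1$ for both algebras. In all other cases only units $y$ contribute. The result is then zero unless $\mu$ has conductor $x$, when it is the product of the Gauss sums of $\mu$ and $\bar\mu\circ\NE$. By Davenport--Hasse it is the same for both algebras.
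\end{proof}

\section{Global co-period}
In this section we compare the two global expansions and prove the theorems of the introduction. The set $S$ always contains $\infty,2,3$ and all primes at which the data at hand are ramified.

\subsection{Preliminaries on theta series}
For $W=\otimes W_v$, let $\theta_W\in\Theta$ be the theta series with Whittaker function $W$. For $\Phi=\otimes\Phi_v$ and $g\in G(\BA_E)$, put
\[\vartheta_\Phi(g)=\sum_{m\in\BQ^\times/\BQ^{\times2}}\ \sum_{(x,y)\in\BQ\oplus E}g\Phi(m;x,y).\]
The sum over $m$ is finite, and $\vartheta_\Phi$ is left invariant under $G(E)$.

By \eqref{homog}, $\Phi_\infty(m;\cdot)$ is odd. So $\Phi(m;0,0)=0$, and \eqref{weilt} shows that $\vartheta_\Phi$ decreases rapidly on $[G]$. If $E$ is a field, it decreases rapidly on $G(E)\bs G(\BA_E)$ for the same reason. If $E=\BQ\times K$, then also $\int\Phi(m;0,Y,0)\,dY=0$. Poisson summation in $Y$ shows that $\vartheta_\Phi(g_1,g_2)$ decreases rapidly in $g_1$, with bounds of uniform moderate growth in $g_2$.

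Call a global datum \emph{regular} if, at some inert prime $p\nmid6ab$, it is a linear combination of the $R_tT_p\Phi^0$ (respectively $R_tT_pW^0$) with $t\in\BZ_p^\times$. Global orbital integrals are the products of the local ones.

\begin{prop}\label{geometric}
For regular data and $b\in\BQ^\times$, with $\theta_W$ restricted to $G_b$,
\[\int_{[G]}\vartheta_\Phi(g)\,dg=2\sum_{x\in\BQ^\times}O_\Phi(x),\qquad\ell_a(\theta_W)=\sum_{x\in\BQ^\times}O_{b/a,W}(x).\]
\end{prop}
\begin{proof}
By \eqref{hecke}, $\widehat{T_p\Phi^0}(m;x,y_0,0,u)$ vanishes if $x=0$. It also vanishes if $u=0$, because cubing permutes $\BF_p$. By the Iwasawa decomposition, the same holds for all $G(\BQ_p)$-translates. So Poisson summation in $y_2$ gives
\[\vartheta_\Phi(g)=2\sum_{\gamma\in N(\BQ)\bs G(\BQ)}\ \sum_{x\neq0}\sum_{y_0}\widehat{\gamma g\Phi}(1;x,y_0,0,1).\]
We now unfold, and the integral over $[N]$ is computed by \eqref{weiln}. The unfolded integral converges absolutely. Indeed, along $d(c^2)$ it involves a Schwartz function of $(c^3x,cy_0,1/c)$, with $x\neq0$.

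By \eqref{toric} and Proposition \ref{FL}(2), $T_pW^0$ has compactly supported Kirillov function. So it dies in the Jacquet module, and the constant term of $\theta_W$ vanishes on the torus. Insert the Fourier expansion of $\theta_W$ and unfold over $K^1$. The second formula follows from \eqref{toric}, the product formula for the Hilbert symbol and Hasse's norm theorem.
\end{proof}

\subsection{Transfer of orbital integrals}
\begin{prop}\label{transfer}
At every place $v$, the two kinds of data give the same space of functions $O_D$.
\end{prop}
\begin{proof}
Neither space depends on $a$, so take $a=1$. Then $\Phi^0$, $T_p\Phi^0$, $(b,W^0)$ and $(b,T_pW^0)$ are self-dual. Duality changes neither $\vartheta_\Phi|_{[G]}$ nor $\ell_1(\theta_W)$. So Proposition \ref{geometric} gives, for regular data of either kind,
\begin{equation}\label{poisson}
\sum_{x\in\BQ^\times}O_D(x)=\sum_{x\in\BQ^\times}O_{D^\vee}(x).
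\end{equation}
For the second kind we may allow arbitrary local $b_v$ at the places in $S$. Indeed, if $\prod_S\eta_v(b_v)=1$, some $S$-unit lies in all these norm classes. Otherwise both sides vanish term by term.

Let $D_S$ and $D'_S$ be data on $\BQ_S=\prod_S\BQ_v$, one of each kind, with $O_{D_S}=O_{D'_S}$. We claim that $\Delta=O_{D_S^\vee}-O_{D_S'^\vee}$ is zero.

Let $p\notin S$ be inert. The Mellin coefficients of $O^1$ are Gauss sums over $\BF_{p^2}$, so none of them vanishes. Hence for any $S$-unit $x_1$, some combination of the dilates of $O^1$ by $\BZ_p^\times$ is the characteristic function of $p^{-2}(x_1+p\BZ_p)$.

Fix $z\in\BQ_S^\times$. By Dirichlet's theorem we can choose $x_1$ so that, for infinitely many inert $p$, we have $z=t^3p^{-2}x_1$ with some $t\in\BQ_S^\times$. Apply \eqref{poisson} to $R_tD_S$ and $R_tD_S'$, with the above function on the dual side at $p$, and subtract. We get
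\[\sum_{x\in\BQ^\times\cap(x_1+p\BZ_p)}\Delta(zx/x_1)\prod_{l\notin S\cup\{p\}}O^0_l(x/p^2)=0.\]
The terms are bounded by those of the convergent series $\sum_{x\in\BZ[1/S],\,x\ne0}|\Delta(zx/x_1)|$. As $p\to\infty$ only $x=x_1$ remains, so $\Delta(z)=0$.

Apply the claim to pure tensors, first with one of the two data equal to zero. This shows that locally $O_D=0$ if and only if $O_{D^\vee}=0$. Next, use Lemma \ref{decomp}(1) to choose matching non-zero data at the other places of $S$. This shows that if $O_D=O_{D'}$ at $v$, then $O_{D^\vee}$ is a non-zero multiple of $O_{D'^\vee}$.

Finally, write $D=D_1+D_2$ as in Lemma \ref{decomp}(2). Both $O_{D_1}$ and $O_{D_2^\vee}$ come from data of the other kind. By what we have just shown, so does $O_{D_2}$.
\end{proof}

\subsection{Isolation of a cuspidal representation}
Let $\lambda(p)$ be the eigenvalue of $T_p$ on $\pi$. The exponents of cuspidal representations of $\GL_2$ are at most $7/64<1/6$ at every place \cite{BB11}. Since $\pi\not\cong\pi\otimes\eta$, we have $\lambda(p)\neq0$ for infinitely many inert $p$.

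Let $\pr$ be the projection onto $\pi^B$ for functions on $[G_b]$, and onto $\pi_E$ for functions on $G(E)\bs G(\BA_E)$ when $E$ is a field. When $E=\BQ\times K$, let it be the projection onto $\pi$ in the first variable.

We use auxiliary operators
\[\CR=\prod_i\frac{T_{p_i}-\lambda_i}{\lambda(p_i)-\lambda_i},\]
where the $p_i\notin S$ are finitely many distinct inert primes. They satisfy $\pr\circ\CR=\pr$. We always take $\lambda_0=0$, which makes the data regular, and $\lambda_1=-\lambda(p_1)$, which kills $\pi\otimes\eta$. Further factors can kill any finite set of eigensystems
\begin{equation}\label{nontemp}
p\mapsto\mu(p)p^{e}+\mu(p)^{-1}p^{-e},\qquad|\mu(p)|=1,\quad e\in\{1/6,1/2\},
\end{equation}
since these values differ from $\lambda(p)$. In particular we kill the one-dimensional representations of the given level.

If $B$ is split, $\theta_W$ is not square integrable on $[G_b]$. However, on a Siegel set it differs from its constant term over $K$ by a rapidly decreasing function. That constant term has exponent $|t|^{2/3}$, so it is a finite sum of eigenfunctions of type \eqref{nontemp} with $e=1/6$. We may therefore assume that $\CR\theta_W$ decreases rapidly. Put
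\[A_X=\frac2{\log\log X}\sum_{p\leq X}\frac{\lambda(p)}p\,T_p\CR,\]
where $p$ runs over the inert primes outside $S\cup\{p_i\}$.

\begin{lem}\label{limit}
Let $\varphi$ be $\theta_W|_{[G_b]}$, or $\vartheta_\Phi$, or a smooth compactly supported function on $[G]$. Then $A_X\varphi\to\pr\varphi$ locally uniformly as $X\to\infty$. The functions $A_X\varphi$ have uniform moderate growth, with bounds independent of $X$.
\end{lem}
\begin{proof}
The function $\CR\varphi$ is a smooth $L^2$-vector orthogonal to the characters. If $E=\BQ\times K$, this is meant in the first variable, with the second as a parameter.

Let $\Pi$ be a cuspidal or unitary Eisenstein constituent, with $T_p$-eigenvalue $\lambda_\Pi(p)$. The averaging acts on it by the scalar
\[\frac2{\log\log X}\sum_{p\leq X}\frac{\lambda(p)\lambda_\Pi(p)}p.\]
Detect inert primes by $(1-\eta(p))/2$. Over a cubic field, primes of degree greater than one contribute $O(1)$ to the corresponding sum over all primes. By Rankin--Selberg theory, the scalar tends to $1$ if $\Pi$ corresponds to $\pi$, to $-1$ if it corresponds to $\pi\otimes\eta$, and to $0$ otherwise. The second case has been killed by $\CR$.

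For Eisenstein $\Pi$ the scalar is bounded. For cuspidal $\Pi$ of analytic conductor $C(\Pi)$, positivity and the convexity bound give
\[\sum_{p\leq X}\frac{|\lambda_\Pi(p)|^2}p\ll\log L^S\Big(1+\frac1{\log X},\Pi\times\Pi\Big)\ll\log\log X+\log C(\Pi).\]
So the scalar is $O(1+\log C(\Pi))$ by Cauchy--Schwarz. Dominated convergence gives convergence in every $L^2$-Sobolev norm, and the Sobolev inequality finishes the proof.
\end{proof}

\subsection{Co-periods and triple product periods}\label{triple}
The next proposition is a form of the theorem of Mao--Rallis \cite{MR00}. We include a proof because we need $\pi_E$ itself, and not a twist of it.

\begin{prop}\label{BC}
The functions $\pr\vartheta_\Phi$ span a dense subspace of $\pi_E$.
\end{prop}
\begin{proof}
Their span is invariant. We first show that it is non-zero. Let $P_h(g)=\sum_{\gamma\in N(\BQ)\bs G(\BQ)}h(\gamma g)$, where $h_p=h^0$ outside $S$ and $h_v$ is supported in the big cell for $v\in S$. Bessel distributions do not vanish on the big cell \cite{Bar97,BM05}. So we can choose $h$ such that $\pr P_h$ has a non-zero Whittaker coefficient at $1$.

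For $v\in S$ choose $\Phi_v$ supported on $x\neq0$ with $I_{\Phi_v}=I_{h_v}$. This is possible because $\Phi_v(m;1,y)$ can be any test function of $(m,y)$. By \eqref{weiln}, the Whittaker coefficients of $\vartheta_\Phi$ and $P_h$ at $1$ are $2\sum_{\zeta\in\BQ^\times} I_\Phi(\zeta)$ and $\sum_{\zeta\in\BQ^\times} I_h(\zeta)$. By Lemma \ref{Kl}, the first is twice the second, and this persists after applying $A_X$. By Lemma \ref{limit}, $\pr\vartheta_\Phi\neq0$.

If $E=\BQ\times K$, we must also check that $\pr\vartheta_\Phi$ lies in $\pi\otimes\pi_K$. In the second variable it is a theta lift to $\mathrm{SO}(3,1)$. The lift of $\pi$ to the orthogonal group of $K$ vanishes, so it is cuspidal by the tower property \cite{Ral84}. By the symmetry of \eqref{hecke}, it has the Hecke eigenvalues of $\pi_K$ at almost all split primes. These have density one in $K$, so they determine $\pi_K$.
\end{proof}

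\begin{lem}\label{period}
For suitable $\CR$, we have $\int_{[G]}A_X\vartheta_\Phi\to\int_{[G]}\pr\vartheta_\Phi$.
\end{lem}
\begin{proof}
We may average $\Phi$ over the maximal compact subgroup of $G(\BA)$. Let $\varphi_0$ denote the constant term of a function $\varphi$ along $N(\BA_E)$. As in \cite{Yam18}, we use mixed truncation to write
\[\int_{[G]}\varphi=\mathcal I(\varphi)+\int_{t\in\BQ^\times\bs\BA^\times,\ |t|>1}\varphi_0(d(t))|t|^{-1}d^\times t.\]
Here $\mathcal I(\varphi)$ is the integral of $\varphi$ with $\varphi_0$ subtracted in the cusp $|t|>1$. On a Siegel set of $G$, the function $\varphi-\varphi_0$ decreases rapidly, with bounds given by those of uniform moderate growth. So Lemma \ref{limit} gives $\mathcal I(A_X\vartheta_\Phi)\to\int_{[G]}\pr\vartheta_\Phi$. It remains to show that the second term tends to zero for $\varphi=T_p\CR\vartheta_\Phi$ as $p\to\infty$.

By \eqref{weiln}, the constant term of $\vartheta_\Phi$ at $d(e)$ is
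\[|\NE e|\sum_m\sum_{x\neq0}\int\Phi(m\NE e;x,y)\,\psi(m\NE e\,\NE y/x)\,dy+\sum_m\sum_{Y\neq0}\Phi(m\NE e;0,Y/e_1,0).\]
The second sum occurs only if $E=\BQ\times K$, where we write $e=(e_1,e_2)$. Apply this to $\CR\Phi$. By \eqref{homog}, the result has the form
\[|\NE e|^{1/2}\big(c_0(\NE e)+c_1(\NK e_2/e_1)\big).\]
Here $c_0$ and $c_1$ are smooth functions on $\BQ^\times\bs\BA^\times$ that decrease rapidly at infinity.

Both also tend to zero at $0$. For $c_1$, let $|e_1|\to\infty$ and use the rapid decay of $\vartheta_{\CR\Phi}$. For $c_0$, let $|\NE e|\to0$, keeping $e_2$ fixed in the case $E=\BQ\times K$. The normalized constant term of a smooth $L^2$-vector orthogonal to the characters tends to zero, by the Riemann--Lebesgue lemma.

Let $\varpi$ be the idele that equals $p$ at $p$ and $1$ elsewhere. The term to be estimated is
\[\sum_\pm\int_{|t|>1}\big(c_0(\varpi^{\pm1}t^3)+c_1(\varpi^{\pm1}t)\big)|t|^{1/2}d^\times t.\]
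The functions $r\mapsto\int c_0(rt^3)|t|^{1/2}d^\times t$ and $r\mapsto\int c_1(rt)|t|^{1/2}d^\times t$, integrated over all $t$, are finite sums of characters of exponent $-1/6$ and $-1/2$. These give eigensystems of type \eqref{nontemp}, which we kill by enlarging $\CR$. Our term is then minus the integral over $|t|\leq1$. This tends to zero by dominated convergence.
\end{proof}

\begin{thm}\label{identity}
Let $\Phi$ and finitely many pairs $(b_i,W_i)$ be global data. Assume that the $b_i$ are $S$-units, and that the vectors are $\Phi^0$ and $W^0$ outside $S$. Suppose that $O_{\Phi_S}(x)=\sum_iO_{b_i/a,W_{i,S}}(x)$ for all $x\in\BQ_S^\times$ with $\prod_S\eta_v(x)=1$. Then
\[\int_{[G]}\pr\vartheta_\Phi(g)\,dg=2\sum_i\ell_a\big(\pr(\theta_{W_i}|_{[G_{b_i}]})\big).\]
\end{thm}
\begin{proof}
The operator $A_X$ is a linear combination of products of $T_p$ over distinct inert primes, each containing $T_{p_0}$. The functions $O^0$ and $O^1$ are supported on norms. So Propositions \ref{FL} and \ref{geometric} give $\int_{[G]}A_X\vartheta_\Phi=2\sum_i\ell_a(A_X\theta_{W_i})$. Since $[K^1]$ is compact, we can let $X\to\infty$ by Lemmas \ref{limit} and \ref{period}.
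\end{proof}

\begin{proof}[Proof of Theorem \ref{factor}]
Suppose that $\pi_E$ is distinguished. By Proposition \ref{BC}, the left side in Theorem \ref{identity} is non-zero for some pure tensor $\Phi$. Proposition \ref{transfer} provides matching local data. We discard the terms with $\prod_S\eta_v(b_v)=-1$, and make $b$ global in the others by \eqref{change}. Some term on the right is then non-zero, so $\CP_B$ and $\ell_a$ are non-zero on the corresponding $\pi^B$.

Conversely, if $\CP_B\neq0$, the functions $\pr\theta_W$ span a dense subspace of $\pi^B$. If also $\ell_a\neq0$, then $\ell_a(\pr\theta_W)\neq0$ for some pure tensor $W$. Transfer $W$ to a vector $\Phi$ and apply Theorem \ref{identity}.
\end{proof}

\subsection{Non-vanishing of toric periods}
\begin{prop}\label{infinite}
If $\CP_B\neq0$, then $\ell_a\neq0$ on $\pi^B$ for infinitely many $a\in\BQ^\times/\BQ^{\times3}$.
\end{prop}
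\begin{proof}
The theta series are the residues at $s=1/6$ of Eisenstein series $\Eis(f_s)$ \cite{KP84}. Here $f_s$ is left invariant under $N(\BA_K)\s(K^\times)$, and $f_s(\s(t^3)g)=|t|_K^{3s+3/2}f_s(g)$. So $\int_{[G_b]}\varphi\,\Eis(f_s)$ has a pole at $s=1/6$ for some $\varphi\in\pi^B$ and some $f_s$.

On $\BP^1(K)$, the group $G_b(\BQ)$ has one orbit with stabilizer $K^1$. If $B$ is split, there is a second orbit with a Borel subgroup as stabilizer, which contributes zero by cuspidality. The function $u\mapsto f_s(\iota_b(u)g)$ on $[K^1]$ is invariant under cubes. Let $f_{s,a}(g)$ be its $\chi_a$-coefficient.

Suppose that only finitely many $\ell_a$ are non-zero, and enlarge $S$ so that these $a$ are $S$-units. For $\mathrm{Re}\,s$ large,
\[\int_{[G_b]}\varphi\,\Eis(f_s)=\sum_a\int_{K^1(\BA)\bs G_b(\BA)}\ell_a(g\varphi)f_{s,a}(g)\,dg.\]
We show that each term converges absolutely for $\mathrm{Re}\,s>0$, which is a contradiction.

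For $p\notin S$, the $K_p^1$-orbits on the tree are indexed by the distance $k\geq0$ to the vertex or apartment of the torus. The $k$-th orbit has measure $O(p^k)$. On it, the torus component of $g_p$ in $G(K_p)$ is $p^k$, up to units and $K_p^1$. This has two consequences.
\begin{itemize}
\item The size of $f_s$ acquires the factor $p^{-k(2\mathrm{Re}\,s+1)}$.
\item The group $K^1(\BZ_p)$ acts on $f_s$ through $\hs p\cdot^{k}$. So $f_{s,a}$ vanishes unless $3\mid k$.
\end{itemize}
Moreover, $\ell_a(g\varphi)$ satisfies the Hecke recursion in $k$. So it is $O(p^{-k/3})$ times its value at $k=0$, by the bound $7/64$. The places outside $S$ therefore contribute at most $\prod_p(1+O(p^{-1-6\mathrm{Re}\,s}))$. At the places in $S$, the same volume count and the boundedness of $\varphi$ suffice.
\end{proof}

\subsection{Eisenstein series on $G_2$}
Let $\alpha$ and $\beta$ be the short and long simple roots of the split exceptional group $G_2$, and write $U_\gamma$ for root subgroups. Let $Q=LU$ be the maximal parabolic subgroup whose Levi factor $L=\GL_2$ contains $U_\beta$. Its modulus character is $|\det|^5$. Let $I(s)$ be induced from $\pi\otimes|\det|^s$.

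The constant term of the Eisenstein series involves
\[\frac{L(s,\pi,\Sym^3)\,\zeta(2s)}{L(s+1,\pi,\Sym^3)\,\zeta(2s+1)},\]
and the local intertwining integrals converge at $s=1/2$ \cite{Sha89,Kim96}. \emph{In this subsection we assume $L(1/2,\pi,\Sym^3)\neq0$.} Then there is a simple pole at $s=1/2$. The constant terms $\CE_U$ of the residues $\CE$ span $\otimes_vJ_v$, where $J_v\subset I_v(-1/2)$ is the Langlands quotient of $I_v(1/2)$. The residues are not generic, because the Whittaker coefficient of the Eisenstein series is holomorphic at $1/2$. We allow smooth sections \cite{Lap08}.

Let $P=MH$ be the other maximal parabolic subgroup. Its radical $H$ is a Heisenberg group with center $U_{3\alpha+2\beta}$. The characters $\psi_f$ of $[H]$ correspond to binary cubic forms $f$. If $h\in\SL_2\subset M$ has first row $\nu=(\nu_1,\nu_2)$, then $u\mapsto\psi_f(h^{-1}uh)$ restricts to $\psi(f(\nu)\,\cdot)$ on $U_\beta$. Write $\CE_f$ for the $\psi_f$-Fourier coefficient.

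We also use the Heisenberg group $H'=\mathcal X\mathcal YU_\beta$ with center $U_\beta$, where
\[\mathcal X=U_{-\alpha}U_{-3\alpha-\beta},\qquad\mathcal Y=U_{\alpha+\beta}U_{3\alpha+2\beta}.\]
The group $\SL_2$ of the root $2\alpha+\beta$ acts on $H'/U_\beta$ by $\Sym^3$, and its torus is the center of $L$. Let $\omega'$ be the Weil representation of $\SL_2\ltimes H'$ on $\CS(\mathcal X)$. For $F\in J_v$ let $W_F(g)$ be the Whittaker functional of $\pi_v$ applied to $F(g)$. For $\phi\in\omega'$ and $h\in\SL_2(\BQ_v)$, put
\[\Lambda_v(h)=\int_{\mathcal X}W_F(uh)\,\overline{\omega'(uh)\phi(0)}\,du.\]
Under $\diag(t,t^{-1})$, the function $W_F$ transforms by $|t|^4$ and the measure by $|t|^{-4}$. So by \eqref{eta}, $\Lambda_v$ lies in the principal series of $\SL_2(\BQ_v)$ induced from $\eta_v|\cdot|$. It is the normalized spherical vector for unramified data. It is non-zero for suitable $F$ when $\phi$ approximates a delta function.

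\begin{prop}\label{pure}
Suppose that $\varepsilon(\pi_p,\Sym^3)=1$ for all split $p$. Then $\CE_f\neq0$ for some residue $\CE$ and some $f=\nu_1^3+a\nu_2^3$ with $a\neq0$.
\end{prop}
\begin{proof}
Suppose not. Let $\vartheta'_\phi$ be the theta series of $\omega'$. Consider the Fourier--Jacobi coefficient
\[\mathcal F(h)=\int_{[H']}\CE(uh)\,\overline{\vartheta'_\phi(uh)}\,du,\]
a function of uniform moderate growth on $[\SL_2]$. Let $\CE^V$ be the coefficient of $\CE$ along $V=U_\beta\mathcal YU_{2\alpha+\beta}$, for the character that is $\psi$ on $U_\beta$ and trivial on the other root groups. Unfolding $\vartheta'_\phi$ shows that the constant term of $\mathcal F$ is
\[\int_{\mathcal X(\BA)}\CE^V(uh)\,\overline{\omega'(uh)\phi(0)}\,du.\]

Expansion along $U_{3\alpha+\beta}$ gives $\CE^V=\sum_{a\in\BQ}\CE_{\nu_1^3+a\nu_2^3}$. By assumption only $a=0$ remains. Now expand along $U_\alpha$. Since $\CE$ is not generic, $\CE^V$ is the Whittaker coefficient of $\CE_U$. So the constant term of $\mathcal F$ is $\Lambda=\otimes\Lambda_v$.

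Since $\eta\neq1$, the Eisenstein series on $\SL_2$ is holomorphic at $\Lambda$. Its constant term is $\Lambda+\mathcal M\Lambda$, where $\mathcal M$ is the intertwining operator. So $\Eis(\Lambda)-\mathcal F$ has constant term $\mathcal M\Lambda$, which transforms by $\eta(t)$ under the torus. In particular $\Eis(\Lambda)-\mathcal F$ is bounded. By equidistribution of long horocycles, its constant term at $\diag(t,t^{-1})h$ tends to its mean as $t\to0^+$ in $\BR$. So $\mathcal M\Lambda$ is constant, and hence zero.

On the other hand, $\mathcal M\Lambda$ is $L^S(1,\eta)/L^S(2,\eta)$ times the product of the $\mathcal M_v\Lambda_v$ for $v\in S$ and a spherical vector. If $v$ is not split, the representation induced from $\eta_v|\cdot|$ is irreducible, so $\mathcal M_v$ is injective. If $v=p$ is split, $\mathcal M_p\Lambda_p$ is a non-zero multiple of $\int_{\SL_2(\BZ_p)}\Lambda_p$. By Proposition \ref{split} this is non-zero for suitable data. We have reached a contradiction.
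\end{proof}

\begin{prop}\label{dist}
If $\CE_f\neq0$ for $f=\nu_1^3+a\nu_2^3$ with $a\neq0$, then $\pi_{E_a}$ is distinguished.
\end{prop}
\begin{proof}
After conjugating by $M(\BQ)$, we may identify $f$ with the norm form on the trace zero plane $E^0\subset E$. Translating by the reflection in $2\alpha+\beta$, we view sections as functions $F_s$ that are left invariant under the opposite radical $U^-$ and satisfy $F_s(lg)=|\det l|^{-s-5/2}\pi(l)F_s(g)$.

There are three double cosets $Q^-gP$. For the two that are not open, $H\cap g^{-1}U^-g$ contains an $M$-conjugate of $U_{2\alpha+\beta}U_{3\alpha+\beta}$. The character $\psi_f$ is non-trivial on this group, since $f$ has no multiple root. This has two consequences.

First, only the open coset contributes to the unfolding. For $\mathrm{Re}\,s$ large,
\begin{gather*}
\Eis(F_s)_f(1)=\sum_{\nu\in\BP(E^0),\ f(\nu)\neq0}\ \prod_v\Psi_v(\nu),\\
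\Psi_v(\nu)=\int_{U_\beta\bs H}W_{F_{s,v}(uh)}\big(d(f(\nu))\big)\,\overline{\psi_f}(h^{-1}uh)\,du.
\end{gather*}
Here $h\in\SL_2$ has first row $\nu$, and $W_{F_{s,v}(uh)}$ is the Whittaker function of the vector $F_{s,v}(uh)\in\pi_v$. The element $\diag(t,t^{-1})\in M$ is $\diag(t^{-1},t^2)$ in $L$. It follows that $\Psi_v(t\nu)=|t|^{1/2-s}\Psi_v(\nu)$.

Second, no non-zero distribution that is left $U^-$-invariant and right $(H,\psi_f)$-equivariant is supported off the open coset. This is Bruhat theory. At the real place it is the criterion of unipotent incompatibility \cite[\S3]{JSZ11}, which applies because $U^-\times H$ is unipotent.

So we can arrange that $\Eis(F_s)_f(1)$ has a pole at $1/2$ while, for $v\in S$, the section is compactly supported modulo $Q^-$ in the open coset. We extend it in $s$ so that $F_{s,v}(uk)$ is independent of $s$ for $u\in H$ and $k$ in the maximal compact subgroup of $\SL_2$. For $\nu$ on the unit sphere of $E_v^0$ we then have $\Psi_v(\nu)=W_{\mathsf v(\nu)}(d(f(\nu)))$. Here $\mathsf v(\nu)\in\pi_v$ is smooth in $\nu$ and independent of $s$.

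For $v\in S$ choose a bump function $\kappa_v\geq0$ on $p^{\BZ}$ or $\BR_{>0}$. We claim that some Whittaker function $W_v$ of $\pi_{E,v}$ satisfies $W_v(d(t\nu))=\kappa_v(t)\Psi_v(\nu)$ for $\nu$ on the unit sphere. By a partition of unity the question is local in $\nu$. Where $f(\nu)\neq0$, use that the Kirillov model contains $C_c^\infty(E_v^\times)$. Near a zero of $f$ we have $E_v=\BQ_v\times K_v$, and the second component $\nu'$ of $\nu$ is invertible and is a coordinate on $E^0_v$. There we use $C_c^\infty(K_v^\times;\pi_v)\subset\pi_{E,v}$, with the vector $\pi_v(d(\NK\nu'))\mathsf v(\nu)$.

Let $\varphi\in\pi_E$ have these components, and be spherical outside $S$. Put $Z_v(\nu)=\int W_v(d(t\nu))|t|^{s-1/2}d^\times t$. For $v\in S$ we have $Z_v=c_v(s)\Psi_v$, with $c_v$ entire and $c_v(1/2)\neq0$. For $p\notin S$, Proposition \ref{unram} gives $Z_p=L(s+1,\pi_p,\Sym^3)\Psi_p$. The Fourier expansion of $\varphi$ now yields
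\[L^S(s+1,\pi,\Sym^3)\prod_{v\in S}c_v(s)\cdot\Eis(F_s)_f(1)=\int_{\BQ^\times\bs\BA^\times}\int_{\BQ\bs\BA}\varphi(n(z)d(t))\,|t|^{s-1/2}\,dz\,d^\times t.\]

The right side converges for $\mathrm{Re}\,s>1/2$. The Euler product on the left converges absolutely at $s=1/2$, so the left side has a pole there. By equidistribution of horocycles, $(s-1/2)$ times the right side tends to a multiple of $\int_{[G]}\varphi$ as $s\to1/2^+$. Hence $\int_{[G]}\varphi\neq0$.
\end{proof}

\subsection{Proof of the main results}\label{proofs}
We use two known theorems.
\begin{itemize}
\item If $\ell_a\neq0$ on $\pi^B$, then $L(1/2,\pi\otimes\rho_a)\neq0$, and $\varepsilon(1/2,\pi_p\otimes\rho_a)=\eta_p(-1)\varepsilon(B_p)$ for all $p$ \cite{Wal85,Tun83,Sai93}.
\item If $\pi_E$ is distinguished, then $L(1/2,\pi_E,\As)\neq0$, and $\varepsilon(1/2,\pi_{E,p},\As)=\eta_p(-1)$ for all $p$ \cite{Pra90,Pra92,PSP08}. Here $\eta$ enters as the discriminant character of $E$. See \cite{Che21} for the agreement of the various definitions of the local factors.
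\end{itemize}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $\CP_B\neq0$. By Proposition \ref{infinite}, some $\ell_a$ is non-zero on $\pi^B$. By Theorem \ref{factor}, $\pi_{E_a}$ is distinguished. The two theorems above and \eqref{asai} give $L(1/2,\pi,\Sym^3)\neq0$ and $\varepsilon(\pi_p,\Sym^3)=\varepsilon(B_p)$ for all primes $p$. Since the central value is non-zero, the global root number is $1$. So the signs agree at infinity as well.

Conversely, suppose that both conditions hold. Since $B\supset K$, the root numbers at split primes are $1$. By Propositions \ref{pure} and \ref{dist}, some $\pi_{E_a}$ is distinguished. By Theorem \ref{factor}, $\CP_{B'}\neq0$ for some $B'\supset K$. The first part shows that $B'\cong B$. The two embeddings in $G(K)$ are then conjugate under some $d(e)$ with $e\in K^\times$, so $\CP_B\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cubic}]
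The global root number is $1$, so the local root numbers are the invariants of a quaternion algebra $B$. It contains $K$ by Remark \ref{rem}. Now apply Theorem \ref{main}, Proposition \ref{infinite} and Waldspurger's theorem. For the elliptic curve, use that $L(1,C/K,\chi_a)\neq0$ forces the $\chi_a$-part of $C(K(\sqrt[3]a))\otimes\BC$ to vanish \cite{Nek12}.
\end{proof}

\appendix
\section{Local integrals on $G_2$}
This appendix proves the two local statements used in the proofs of Propositions \ref{pure} and \ref{dist}. We keep the notation introduced there.

\subsection{The unramified case}
\begin{prop}\label{unram}
For $p\notin S$ and spherical data, $Z_p(\nu)=L(s+1,\pi_p,\Sym^3)\Psi_p(\nu)$.
\end{prop}
\begin{proof}
In the spirit of Casselman--Shalika \cite{CS80}, we show that both sides have two symmetries which determine them. Let $\nu$ be primitive and put $j=\val f(\nu)$. Let $\gamma^{\pm1}$ be the Satake parameters of $\pi_p$, and put $x=\gamma^{-3}p^{-s}$ and $y=\gamma^2$. By analytic continuation we may take $x$ and $y$ small. Define
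\[\Xi=(1-y/p)\gamma^jp^{j/2}\,\Psi_p,\qquad\Xi'=(1-y/p)\gamma^jp^{j/2}\,Z_p/L(s+1,\pi_p,\Sym^3).\]
We claim that each is a power series in $x,y$, whose coefficients are functions on $\BP^1(\BZ_p)$, with constant term $1$ and with the following properties.
\begin{enumerate}
\item[(a)] After division by $(1-y/p)\gamma^j$, the coefficient of each power of $p^{-s}$ is a Laurent polynomial in $\gamma$ that is invariant under $\gamma\mapsto\gamma^{-1}$.
\item[(b)] Take the coefficient of $y^m$, and its component of exact level $p^c$ under $\SL_2(\BZ_p)$. This has the form $(1-x/p)^{\min(c,1)}R(x)$, with $R$ a polynomial satisfying $R(x)=x^{m-c}R(1/x)$.
\end{enumerate}
Property (a) holds because these coefficients are finite combinations of values of spherical Whittaker functions.

For (b), let $\mathcal L\subset\BZ_p^2$ be a lattice of index $p^m$, and put $k_{\mathcal L}(\nu)=\min\{k:p^k\nu\in\mathcal L\}$. We check that $y^m(x/p)^{k_{\mathcal L}}$ satisfies (b). Let $\mathcal L$ have elementary divisors $p^{l}$ and $p^{l+e}$. In suitable coordinates, $k_{\mathcal L}=l+e-\min(e,\val\nu_1)$. The case $e=0$ is clear. For $e\geq1$ the mean is proportional to
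\[x^l\big(1+(1-1/p)(x+\dots+x^{e-1})+x^e\big).\]
For $1\leq c\leq e$, the component of level $p^c$ is proportional to $x^l(1-x/p)(1+x+\dots+x^{e-c})$. There are no other components. Since $m=2l+e$, property (b) holds.

Now insert the Jacquet integral of $\pi_p$ into $\Psi_p$. This gives
\[\Xi(\nu)=\int_HF^0(hu)\overline{\psi_f}(u)\,du,\]
where $F^0$ is the spherical vector induced from the opposite Borel subgroup. It takes the value $(x/p)^{k}(y/p)^{m}$ at $\alpha^\vee(p^{-k})\beta^\vee(p^{-m})$. Let $\mu(u)\in M$ be the Iwasawa component of $u$ for $P^-$, and put $\mathcal L=\BZ_p^2\mu(u)^{-1}\subset\BZ_p^2$, of index $p^m$. Then $F^0(hu)=(y/p)^m(x/p)^{k_{\mathcal L}(\nu)}$. The set of $u$ with a given $m$ is compact, and equals $H(\BZ_p)$ for $m=0$. This proves the claim for $\Xi$.

For $\Xi'$, the Hecke eigenvalue of $\pi_E$ at an ideal $\mathfrak n\subset\CO_{E_p}$ is $\gamma^{-\val\NE\mathfrak n}\sum_{\mathfrak d\mid\mathfrak n}y^{\val\NE\mathfrak d}$. Hence
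\[\gamma^jp^{j/2}Z_p=\sum_{k\geq0}(x/p)^k\sum_{\mathfrak d\ni p^k\nu}y^{\val\NE\mathfrak d}.\]
Also $L(s+1,\pi_p,\Sym^3)^{-1}=\prod_{i=0}^3(1-xy^i/p)$. Sum over $k$ and over the powers of $p$ dividing $\mathfrak d$. We get
\[\Xi'=(1-y/p)(1-xy/p)(1-xy^2/p)\sum_{p\nmid\mathfrak d}y^{\val\NE\mathfrak d}(x/p)^{k_{\mathfrak d\cap E^0_p}(\nu)}.\]
If $p\nmid\mathfrak d$, then $\Tr\,\mathfrak d=\BZ_p$, so $\mathfrak d\cap E_p^0$ has index $\NE\mathfrak d$. The first three factors together are invariant under $(x,y)\mapsto(1/x,xy)$, so multiplication by them preserves (b). This proves the claim for $\Xi'$.

Suppose that $\Xi\neq\Xi'$. Choose a non-zero coefficient $\Delta(\nu)$ of $x^ky^m$ in the difference, with $m$ minimal and then $k$ minimal. By (b), $c=m-2k$ is non-negative and $\Delta$ depends only on $\nu$ modulo $p^c$. By (a), $\Delta(\nu)=0$ unless $j\geq2m-3k$. Since $(k,m)\neq(0,0)$, we have $2m-3k>c$. But $f$ has simple roots modulo $p$, so every class modulo $p^c$ contains a point with $j\leq c$. Thus $\Delta=0$, a contradiction.
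\end{proof}

\subsection{The split case}
\begin{prop}\label{split}
Let $p\equiv1\pmod3$ and $\varepsilon(\pi_p,\Sym^3)=1$. Then $\int_{\SL_2(\BZ_p)}\Lambda_p\neq0$ for some $F\in J_p$ and $\phi\in\omega'$.
\end{prop}
\begin{proof}
Let $r_\pm$ be Savin's minimal representations of the cubic cover of $G_2(\BQ_p)$, for the two faithful characters of $\mu_3$. We use the following properties \cite{Sav93,GRS97}.
\begin{enumerate}
\item[(i)] For $m\neq0$, the $(U_\beta,\psi(m\,\cdot))$-coinvariants of $r_\pm$ form the Weil representation of $\SL_2\ltimes H'$ with that central character. We denote it here by $\omega'_m$. The same holds for the conjugate group $H$.
\item[(ii)] If the $(H,\psi_f)$-coinvariants are non-zero, then $f$ is a multiple of the cube of a linear form. If $f$ is a multiple of $\nu_1^3$, possibly zero, then $U_\alpha$ acts trivially on them.
\item[(iii)] The Jacquet module $(r_\pm)_U$ is $\sigma_\pm\otimes|\det|$, where $\Theta_p=\sigma_+\otimes\sigma_-$.
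\end{enumerate}
By \cite[Theorem 1.1]{CFS25}, the hypothesis gives a non-zero $\GL_2$-map $q:\sigma_+\otimes\sigma_-\to\pi_p$. By (iii) and Frobenius reciprocity, it induces a non-zero map $r_+\otimes r_-\to I_p(-1/2)$.

\emph{The image is $J_p$.} Under our hypothesis, $I_p(-1/2)$ has length two, and $J_p$ is its unique irreducible submodule (\cite{Mui97}; see \cite[\S3]{GS23}). For a principal series $\pi_p$, the two constituents are induced from a character and a twisted Steinberg representation of $M$, and are irreducible because the exponent is less than $1/2$. Since $I_p(-1/2)$ is generic, it suffices to show that $r_+\otimes r_-$ is not.

The coinvariants of $r_+\otimes r_-$ under the center of $H$ form a sheaf over the pairs of central characters $(m,-m)$. For $m\neq0$, by (i), the fiber is the Schwartz space of $H/U_{3\alpha+2\beta}$, with $H$ acting by multiplication by characters and $U_\alpha$ acting geometrically. For $m=0$ we use (ii), noting that two multiples of cubes with sum $\nu_1^3$ are both multiples of $\nu_1^3$. In each case $U_\alpha$ acts trivially on the $\psi_{\nu_1^3}$-coinvariants. So $r_+\otimes r_-$ is not generic.

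\emph{The map $q$ is non-zero on $V_+^\infty\otimes V_-^\infty$.} Here, for $z\in\BP^1$, we let $V_\pm^z\subset\sigma_\pm$ be the kernel of the Jacquet map for the unipotent subgroup fixing $z$. Suppose that $l_0+l_1+l_\infty=0$, where $l_z$ is a functional on $\sigma_\pm$ vanishing on $V_\pm^z$. Then $l_1$ is fixed by $\s(t^3)$ for all units $t$. So it is invariant under two different unipotent subgroups, and therefore vanishes. Likewise $l_0=l_\infty=0$. It follows that $\sigma_\pm$ is the sum of the pairwise intersections of $V_\pm^0,V_\pm^1,V_\pm^\infty$. Hence $\sigma_+\otimes\sigma_-=\sum_zV_+^z\otimes V_-^z$, and the claim follows by equivariance.

In the Kirillov model $V_\pm^\infty=C_c^\infty(\BQ_p^\times)$. So $q$ followed by the Whittaker functional is given on $V_+^\infty\otimes V_-^\infty$ by a non-zero distribution $\mathsf k$ on the line $\{(m,1-m):m\neq0,1\}$.

\emph{Conclusion.} Take vectors $v_\pm\in r_\pm$ in the kernel of the $U_\beta$-Jacquet map. By (i), they are compactly supported sections $m\mapsto v_{\pm,m}\in\omega'_m$ over $\BQ_p^\times$. With suitable normalizations, their images in $\sigma_\pm$ are the functions $m\mapsto v_{\pm,m}(0)$. For the image $F\in J_p$ of $v_+\otimes v_-$ we get $\Lambda_p=\langle\mathsf k,\Lambda^{(m)}\rangle$, where
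\[\Lambda^{(m)}(h)=\int_{\mathcal X}\omega'_m(uh)v_{+,m}(0)\;\omega'_{1-m}(uh)v_{-,1-m}(0)\;\overline{\omega'_1(uh)\phi(0)}\,du.\]

The $H'$-coinvariants of $\omega'_m\otimes\omega'_{1-m}\otimes\omega'_{-1}$ form the Weil representation $\omega'_{m(1-m)}$ of $\SL_2$, and $\Lambda^{(m)}(1)$ is evaluation at $0$ on it. So the $\Lambda^{(m)}$ span all the functions $h\mapsto\omega'_{m(1-m)}(h)\phi'(0)$.

Some such function has non-zero integral over $\SL_2(\BZ_p)$. For $\omega'_1$, take the characteristic function of the standard lattice. The general case follows by conjugating with $\GL_2(\BQ_p)$, since this integral is the unique invariant functional on the principal series.

Finally, choose $m$ in the support of $\mathsf k$, and vectors for which $\int\Lambda^{(m)}\neq0$. This integral is locally constant in $m$. Cut $v_+$ off to a small compact open set near $m$ on which $\mathsf k$ has non-zero mass. Then $\int\Lambda_p\neq0$.
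\end{proof}

\end{document}
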